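\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\id}{id}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Cd#1{(\C^#1,0)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\obra}[3]{{\sc #1} {\em #2}. {#3}.}

\title{Counting the petals of two-dimensional biholomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each characteristic direction $[v]$ of a tangent to the identity diffeomorphism $F$ of $\Cd2$ we attach an explicit integer $N(F,[v])$, and we show that at least $N(F,[v])$ disjoint parabolic curves are tangent to $[v]$. Curves of fixed points are allowed, and the bound is sharp. We also show that an isolated fixed point of multiplicity $\mu$ has at least $\mu-1$ parabolic curves, as in the Leau--Fatou theorem. In higher dimension we obtain this last bound for semi-quasihomogeneous germs.
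\end{abstract}

\maketitle

\section{Introduction}

Take a germ $F\in\Diff\Cd2$, tangent to the identity and different from it,
$$F(x,y)=\bigl(x+f(x,y),\,y+g(x,y)\bigr),$$
and let $(f_{k+1},g_{k+1})$ be the homogeneous part of lowest degree of $(f,g)$. The \emph{order} of $F$ is $k+1\ge2$. The zeros $[v]\in\mathbb P^1_\C$ of $xg_{k+1}-yf_{k+1}$ are the \emph{characteristic directions}, and those where $f_{k+1}$ and $g_{k+1}$ both vanish are \emph{degenerate}. If every direction is characteristic, $F$ is \emph{dicritical}.

By a \emph{petal} of a germ of diffeomorphism $F$, in any dimension, we mean a non-constant holomorphic map $\phi$, defined on a half-plane $\{\real t>R\}$, such that
$$F(\phi(t))=\phi(t+1)\qquad\text{and}\qquad \phi(t)\to0\ \text{ as } |t|\to\infty.$$
Two petals are identified if they agree on a half-plane up to a translation of $t$. A petal is \emph{tangent} to $[v]$ if $[\phi(t)]\to[v]$. Petals parametrize parabolic curves, and distinct petals are disjoint (Lemma~\ref{petals}). In dimension one, the Leau--Fatou theorem says that a fixed point of multiplicity $\mu$ has exactly $\mu-1$ petals. What is the corresponding count in dimension two, and how is it shared among the characteristic directions?

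\'Ecalle \cite{Eca} and Hakim \cite{Hak} found $k$ parabolic curves tangent to any non-degenerate direction, and Abate \cite{Aba} found $k$ parabolic curves at any isolated fixed point. After work of Molino \cite{Mol}, Vivas \cite{Viv} and L\'opez-Hernanz, Raissy, Rib\'on and Sanz \cite{LRRS}, an arbitrary direction was treated by L\'opez-Hernanz and Rosas \cite[Theorem~1]{LR}. They proved that, unless a curve of fixed points is tangent to $[v]$, there are $k$ parabolic curves or domains along $[v]$, at least one of which is or contains a parabolic curve. See \cite{Lop} for a recent survey, \cite{LR2,Mor} for flower theorems for reduced germs, and \cite{DF} for an upper bound on the number of robust parabolic curves of certain flows. The lower bound $k$ does not depend on how many directions have merged into $[v]$, nor on how degenerate $[v]$ is.

In Sections~\ref{sec:fields} and~\ref{sec:diffeos} we define an integer $N(F,[v])$ for every $F$ and every characteristic direction $[v]$. To describe it in the main case, assume that $[v]=[1:0]$ and put
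$$P(x,u)=\frac{f(x,xu)}{x^{k+1}},\qquad Q(x,u)=\frac{g(x,xu)-uf(x,xu)}{x^{k+1}}.$$
If no curve of fixed points is tangent to $[v]$, then
\begin{equation}\label{eq:Nv}
N(F,[v])=\begin{cases} k\,(x,Q)_0+(P,Q)_0&\text{if $F$ is not dicritical,}\\
k+(k+1)(x,P)_0+(P,Q/x)_0&\text{if $F$ is dicritical,}\end{cases}
\end{equation}
where $(\cdot,\cdot)_0$ is the intersection multiplicity. In the first line, $(x,Q)_0\geq1$ is the multiplicity of $[v]$ as a zero of $xg_{k+1}-yf_{k+1}$, and $(P,Q)_0$ is positive exactly when $[v]$ is degenerate. The main result is the following.

\begin{Theorem}\label{main1}
Let $[v]$ be a characteristic direction of a tangent to the identity germ $F\in\Diff\Cd2$ of order $k+1$. Then $F$ has at least $N(F,[v])$ petals tangent to $[v]$. More precisely, one of the following assertions is true:
\begin{itemize}
\item[1.] Only finitely many formal invariant curves not consisting of fixed points are tangent to $[v]$, and there are $N(F,[v])$ petals whose orbits are asymptotic to these curves.
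\item[2.] Uncountably many petals are tangent to $[v]$.
\end{itemize}
If $N(F,[v])>0$, there are $k$ petals tangent to $[v]$ all of whose orbits are mutually asymptotic. If no curve of fixed points is tangent to $[v]$, then $N(F,[v])\ge k$, and the inequality is strict when $[v]$ is degenerate or is a multiple zero of $xg_{k+1}-yf_{k+1}\not\equiv0$.
\end{Theorem}

The total count takes the same form as in dimension one. The \emph{multiplicity} of an isolated fixed point is the multiplicity of the origin as a zero of $F-\id$.

\begin{Theorem}\label{main2}
Let $F\in\Diff\Cd2$ have an isolated fixed point of multiplicity $\mu$, and assume that both eigenvalues of $DF(0)$ are equal to $1$. Then each of $F$ and $F^{-1}$ has at least $\mu-1$ petals.
\end{Theorem}

Neither bound can be raised. Denote $H_G=G_y\partial_x-G_x\partial_y$.

\begin{Theorem}\label{main3}
Let $G$ be a reduced holomorphic germ with $G(0)=0$, let $h\not\equiv0$ be a holomorphic germ such that $hH_G$ has order at least two, and let $F$ be the time-one map of $hH_G$. Then $F$ has exactly $N(F,[v])$ petals tangent to each characteristic direction $[v]$, and every non-trivial orbit converging to $0$ eventually lies in one of these petals. If $h=1$, the total number of petals is $\mu-1$.
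\end{Theorem}

As in \cite{LR}, the dynamics comes from separatrices and saddle-nodes of the infinitesimal generator. What we add is an exact accounting of their contributions, and a construction of petals in all the attracting directions.

One would like to have Theorem~\ref{main2} in every dimension. We do not achieve this in general. In the last section we prove it for semi-quasihomogeneous germs of $\Cd n$.

\section{Formal vector fields}\label{sec:fields}

We use the terminology of \cite{LR}; the classical facts recalled here can be found in \cite{CCD}. Write a nonzero formal vector field in $\Cd2$ as
$$X=hV,\qquad V=A\partial_x+B\partial_y,$$
with $A$ and $B$ coprime. We call $V$ the \emph{saturation} of $X$ and put $\mu(V)=(A,B)_0$. A \emph{separatrix} is an irreducible formal curve invariant by $X$. It is \emph{fixed} if it is a branch of $h=0$, and \emph{strict} if it is invariant by $V$. We call it \emph{free} if it is not fixed; free separatrices are strict.

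Let $\Gamma$ be an irreducible curve, with multiplicity $m_\Gamma$ and primitive parametrization $\sigma(s)$. If $\Gamma$ is invariant by a vector field $Y$, we write $Y\circ\sigma=\upsilon(s)\sigma'$ and set $\mu(Y,\Gamma)=\ord\upsilon$. For a free separatrix $S$ we define
$$q(S)=\mu(X,S)-1.$$
This number is unchanged by blow-ups. If $X$ has order $k+1$, comparing orders in $X\circ\sigma=\upsilon\sigma'$ gives $q(S)\ge km_S\geq k$.

A singular saturated field $V$ is \emph{reduced} if its eigenvalues satisfy $\lambda_1\ne0$ and $\lambda_2/\lambda_1\notin\Q_{>0}$. It then has exactly two separatrices $S_1,S_2$, which are smooth and transverse. If $S_1$ corresponds to $\lambda_1$, then $\mu(V,S_1)=1$ and $\mu(V,S_2)=\mu(V)$. When $\lambda_2\neq0$ we have $\mu(V)=1$. When $\lambda_2=0$, $V$ is a \emph{saddle-node} and $S_2$ is its \emph{weak} separatrix.

A blow-up is \emph{dicritical} if the exceptional line is not invariant by the saturation of the transform. By Seidenberg's theorem \cite{Sei}, finitely many blow-ups at singular points of the saturation make it non-singular or reduced everywhere. Further blow-ups are non-dicritical and preserve this property.

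\subsection*{\emph{The number $N(X)$}}
Let $\psi$ be a reduced equation of the union of the fixed strict separatrices, with $\psi=1$ if there are none. For each fixed separatrix $\Gamma$, let $a_\Gamma$ be its multiplicity as a component of $h=0$, and put
$$e_\Gamma=\begin{cases}\mu(V,\Gamma)-\mu(H_\psi,\Gamma)&\text{if $\Gamma$ is strict,}\\
\ord\det(V\circ\sigma,\sigma')+1-\ord(\psi\circ\sigma)&\text{otherwise.}\end{cases}$$
The first expression is an index of GSV type, see \cite{Bru}. We define
$$N_0(X)=\mu(V)-1-\sum_{\Gamma\text{ fixed, strict}}\bigl(\mu(V,\Gamma)-1\bigr),\qquad N(X)=N_0(X)+\sum_{\Gamma\text{ fixed}}a_\Gamma e_\Gamma.$$
These numbers do not depend on the coordinates or on the choice of $V$ and $\psi$. If $X$ is saturated, then $N(X)=\mu(X)-1$.

\begin{lemma}\label{additivity}
Assume that $X$ has order at least two and that the blow-up $\pi$ at the origin is non-dicritical. Let $D=\pi^{-1}(0)$, and let $X_p$ be the transform of $X$ at $p\in D$. Then $N(X)=\sum_{p\in D}N(X_p)$.
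\end{lemma}

\begin{proof}
Let $\nu$ and $\ell$ be the orders of $V$ and $\psi$, and put $\rho=\nu+1-\ell$. Choose linear coordinates such that the line $x=0$ is not tangent to a fixed separatrix and is not a zero of $xB_\nu-yA_\nu$. The point of $D$ given by this line contributes nothing to the sums below, so we work in the chart $y=xu$. Tildes denote strict transforms.

The series $A$ and $C=xB-yA$ have orders $\nu$ and $\nu+1$, and
$$\pi^*V=x^{\nu-1}\tilde V,\qquad \tilde V=x\tilde A\partial_x+\tilde C\partial_u.$$
The fixed separatrices of $X_p$ are the curves $\tilde\Gamma$ through $p$ and the line $D$. The latter is strict and has $a_D=\nu-1+\sum a_\Gamma m_\Gamma\ge1$. Hence $x\tilde\psi$ plays the role of $\psi$.

Since $(A,C)_0=\nu+\mu(V)$, Noether's formula gives
$$\sum_p\bigl(\mu_p(\tilde V)-\mu_p(\tilde V,D)\bigr)=\sum_p(\tilde A,\tilde C)_p=\mu(V)-\nu^2.$$
For strict $\Gamma$ we have $\mu(\tilde V,\tilde\Gamma)=\mu(V,\Gamma)-(\nu-1)m_\Gamma$. Therefore
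$$\sum_pN_0(X_p)=N_0(X)+1-\nu^2+(\nu-1)\ell=N_0(X)-(\nu-1)\rho.$$
Next,
$$\sum_pe_{D,p}=\sum_p\bigl((x,\tilde C)_p-(x,\tilde\psi)_p\bigr)=\nu+1-\ell=\rho.$$

Finally, we claim that $e_{\tilde\Gamma}=e_\Gamma-\rho m_\Gamma$ for every fixed $\Gamma$. Note that $\psi\circ\pi=x^{\ell-1}(x\tilde\psi)$ and $\pi^*(dx\wedge dy)=x\,dx\wedge du$. If $\Gamma$ is strict, it follows that $\pi^*H_\psi=x^{\ell-2}H_{x\tilde\psi}$ along $\tilde\Gamma$. If it is not, then $\det(V\circ\sigma,\sigma')=x^\nu\det(\tilde V\circ\tilde\sigma,\tilde\sigma')$. In both cases the claim follows, because $x$ has order $m_\Gamma$ along $\tilde\Gamma$. Adding up,
$$\sum_pN(X_p)=N(X)-(\nu-1)\rho-\rho\sum a_\Gamma m_\Gamma+a_D\rho=N(X).\qedhere$$
\end{proof}

\begin{proposition}\label{trichotomy}
If $X$ has order at least two, one of the following holds:
\begin{enumerate}[a)]
\item $X$ has finitely many free separatrices $S$, and $\sum_S q(S)=N(X)$.
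\item $X$ has uncountably many free separatrices.
\item After finitely many blow-ups at points where the transform has order at least two, there is a point $p$ such that $X_p=x^ay^bV$, where $a\ge1$, $b\ge0$ and $V$ is a saddle-node with weak separatrix $\{x=0\}$.
\end{enumerate}
\end{proposition}

For saturated $X$, the identity in a) is a case of known formulas for the Milnor number of a foliation; see \cite{CLS} and \cite[Proposition~4.7]{FGS}.

\begin{proof}
Apply Seidenberg's theorem. If some blow-up is dicritical, a separatrix crosses its exceptional line at all but finitely many points, and b) holds. Otherwise there are finitely many separatrices. We then continue, performing at least one blow-up in total, until the total transform of their union has normal crossings.

The transform of $X$ has order at least two at every center. Indeed, by induction each center after the first lies on a fixed strict exceptional component, and it is either singular for the saturation or contained in a second fixed separatrix. By Lemma~\ref{additivity}, $N(X)$ is the sum of the numbers $N(X_p)$ over the points $p$ of the final exceptional divisor $E$.

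Assume that c) fails, and let $V$ be the saturation at $p\in E$. If $V$ is non-singular, then $E$ is its integral curve, and there is at most one other fixed separatrix, which is smooth and transverse to $E$. No free separatrix passes through $p$, and $N_0(X_p)$ and all the $e_\Gamma$ vanish.

If $V$ is singular, the normal crossings condition implies that its two separatrices are the only separatrices of $X_p$. Since c) fails, neither is both fixed and weak. If both are fixed, then $\mu(V)=1$, and again $N_0(X_p)$ and the $e_\Gamma$ vanish. If one of them, say $S$, is free, then $X_p=x^aV$ with $E=\{x=0\}$, $\mu(V,E)=1$ and $\mu(V,S)=\mu(V)$. Hence
$$N(X_p)=\mu(V)-1+a=q(S).$$
Each free separatrix of $X$ appears at exactly one such point, so a) holds.
\end{proof}

\section{Diffeomorphisms}\label{sec:diffeos}

A tangent to the identity germ $F\in\Diff\Cd2$ is the exponential of a unique formal vector field $X=\log F$ of order at least two. We use the following standard facts, see \cite{BCL,Rib} or \cite[Section~3]{LR}.

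The field $X$ and the map $F-\id$ have the same homogeneous part of lowest degree, and $X$ and $F$ have the same formal invariant curves. The tangent lines of these curves are characteristic directions. The restriction of $F$ to a free separatrix $S$ has the form $s\mapsto s+cs^{q(S)+1}+\cdots$ with $c\ne0$. After a blow-up, $F$ lifts to a map fixing the exceptional line $D$ pointwise, whose germ at $p\in D$ is $F_p=\exp X_p$. This germ is tangent to the identity whenever $X_p$ has order at least two, and in particular when $p$ is a characteristic direction.

We set $N(F)=N(\log F)$ and, if $p\in D$ corresponds to $[v]$,
$$N(F,[v])=N(F_p).$$
If $F$ is not dicritical, Lemma~\ref{additivity} shows that $N(F)$ is the sum of the numbers $N(F,[v])$ over the characteristic directions.

Put $z=(x,y)$ and view $X$ as a column vector. Since $X^j(z)=D(X^{j-1}(z))\cdot X$, we have
\begin{equation}\label{eq:ideal}
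F-\id=(I+\mathcal M)X,\qquad \mathcal M=\sum_{j\ge2}\frac{D(X^{j-1}(z))}{j!},\qquad \mathcal M(0)=0.
\end{equation}
Thus the components of $F-\id$ and those of $X$ generate the same ideal. In particular, the fixed separatrices are the analytic branches of the fixed set of $F$, and $N(F)=\mu-1$ at an isolated fixed point of multiplicity $\mu$.

\begin{lemma}\label{smoothfixed}
If $F-\id=x^a(A,B)$ with $a\ge1$ and $A,B$ coprime, then
$$N(F)=\begin{cases}(A,B)_0+(a-1)(x,B)_0&\text{if $x$ divides $A$,}\\ (A,B)_0-1+a\bigl((x,A)_0+1\bigr)&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
By \eqref{eq:ideal}, $X=x^aV$ with $(A,B)=(I+\mathcal M)V$, so $\mu(V)=(A,B)_0$. The upper right entry of $\mathcal M$ is divisible by $x$, so modulo $x$ the series $A$ is a unit times $V(x)$. Hence $\Gamma=\{x=0\}$ is strict if and only if $x$ divides $A$. In that case $e_\Gamma=\mu(V,\Gamma)=(x,B)_0$. Otherwise $e_\Gamma=(x,A)_0+1$.
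\end{proof}

With the notation of the introduction,
$$F_p(x,u)=\Bigl(x+x^{k+1}P,\ u+\frac{x^kQ}{1+x^kP}\Bigr).$$
If no curve of fixed points is tangent to $[v]$, Lemma~\ref{smoothfixed} applies to $F_p$, with $a=k$ in the non-dicritical case and $a=k+1$ in the dicritical case. This gives \eqref{eq:Nv}.

\subsection*{\emph{Petals}}
A \emph{parabolic curve} is a simply connected, forward invariant, one-dimensional complex submanifold with $0$ in its boundary, on which the iterates of $F$ converge to $0$. An orbit is \emph{asymptotic} to a formal curve $S$ if its lifts by the successive blow-ups along $S$ converge to the infinitely near points of $S$. For $S=\{y=\hat y(x)\}$, this means that along the orbit $y$ admits $\hat y(x)$ as asymptotic expansion. Orbits are \emph{mutually asymptotic} if their successive lifts converge to the same sequence of infinitely near points.

\begin{lemma}\label{petals}
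In any dimension, two petals whose images meet are the same. Every petal is an injective immersion, contains no fixed point, and maps each smaller half-plane onto a parabolic curve.
\end{lemma}

\begin{proof}
If $\phi_1(t_1)=\phi_2(t_2)$, the map $\phi_1(t_1+s)-\phi_2(t_2+s)$ is bounded on $\{\real s>0\}$ and vanishes at the positive integers. These violate the Blaschke condition, so the map vanishes identically.

In particular, a non-injective petal would be periodic, which is impossible since it is non-constant and tends to $0$ at infinity. Injectivity excludes fixed points. If $\phi'(t_0)=0$, then $\phi'(t_0+n)=0$ for all $n\geq0$, and the same argument gives $\phi'\equiv0$. Finally, on a smaller closed half-plane, $\phi$ extends continuously and injectively to the one-point compactification, so it is an embedding.
\end{proof}

The exceptional line is pointwise fixed, so it meets no petal of $F_p$. Hence the petals of $F_p$ correspond bijectively to the petals of $F$ tangent to $[v]$.

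\section{Proof of Theorem~\ref{main1}}

The proof rests on two existence statements for a tangent to the identity germ $F\in\Diff\Cd2$.

\begin{proposition}\label{separatrix}
For each free separatrix $S$ of $\log F$ there are $q(S)$ petals whose orbits are asymptotic to $S$.
\end{proposition}

\begin{proposition}\label{saddlenode}
Assume that $\log F=x^ay^bV$ in analytic coordinates, where $a\ge1$, $b\ge0$ and $V$ is a saddle-node with weak separatrix $\{x=0\}$. Then there are uncountably many petals whose orbits are asymptotic to $\{x=0\}$.
\end{proposition}

In \cite{LRRS}, a free separatrix is shown to carry $q(S)$ stable manifolds, each of which is a curve or a domain. We use the same preparation, which goes back to \cite{Hak}. The coordinates in the proof of Proposition~\ref{saddlenode} are those behind the parabolic domains of \cite{Viv}.

These propositions give the total count.

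\begin{theorem}\label{total}
Let $F\in\Diff\Cd2$ be tangent to the identity, $F\ne\id$. Then $F$ has uncountably many petals, or else $\log F$ has finitely many free separatrices and $\sum_Sq(S)=N(F)$. In both cases $F$ has at least $N(F)$ petals.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{trichotomy} to $\log F$. In cases a) and b) use Proposition~\ref{separatrix}, noting that an orbit is asymptotic to at most one curve. In case c) the fixed separatrices are analytic, so the coordinates can be taken analytic. We then apply Proposition~\ref{saddlenode} to the transform of $F$ and blow down.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $p$ correspond to $[v]$. The free separatrices of $\log F_p$ are the strict transforms of those of $\log F$ tangent to $[v]$. So the alternative is Theorem~\ref{total} for $F_p$, together with Proposition~\ref{separatrix}.

Assume that $N(F,[v])>0$. A free separatrix $S$ tangent to $[v]$ provides $q(S)\ge k$ petals with mutually asymptotic orbits. If there is no such separatrix, $\log F_p$ is in case c) of Proposition~\ref{trichotomy}, and Proposition~\ref{saddlenode} provides them. The last assertion follows from \eqref{eq:Nv}.
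\end{proof}

To prove the two propositions we first solve some linear difference equations. Fix $\gamma\in[0,1)$ and $c\in\C^*$, with $\real c\ne0$ if $\gamma=0$. Put
$$(\Phi,\beta)=(ct^\gamma/\gamma,\ \gamma)\ \text{ if }\gamma>0,\qquad (\Phi,\beta)=(c\log t,\ 1/2)\ \text{ if }\gamma=0,$$
and
$$\lambda(t)=e^{\Phi(t+1)-\Phi(t)}=1+ct^{\gamma-1}+o(|t|^{\gamma-1}).$$
Choose $\alpha\in(\pi/2,2\pi/3)$ such that $\beta\alpha<\pi/2$ and, if $\gamma>0$, $\real(ce^{\pm i\beta\alpha})\ne0$. For $R>0$ let
$$U_R=\{t:\ |\arg t|<\alpha,\ |\arg(t^\beta-R^\beta)|<\beta\alpha\}.$$
The variable $\zeta=t^\beta$ maps $U_R$ onto a convex sector $\Sigma$ with vertex $R^\beta$. The domain $U_R$ lies in $\{|t|>R\}$, and it contains the point $R+1$ and a right half-plane.

\begin{lemma}\label{linear}
There is a constant $C$ such that, for all large $R$, we have $U_R+1\subset U_R$ and there are linear operators $T_0$ and $T$ with the following properties, for $g$ holomorphic on $U_R$.
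\begin{enumerate}[1.]
\item If $|g|\le1$, then $w=T_0g$ is holomorphic on $U_R$ and satisfies
$$w(t+1)-w(t)=g(t),\qquad w(R+1)=0,\qquad |w|\le C|t|.$$
If $|g|\le|t|^{-1}$, then $|w|\le C\log|t|$.
\item If $|g|\le|t|^{\gamma-1}$, then $\eta=Tg$ is holomorphic on $U_R$ and satisfies
$$\eta(t+1)-\lambda(t)\eta(t)=g(t),\qquad |\eta|\le C.$$
\end{enumerate}
On these sets of functions, both operators are continuous for the topology of compact convergence.
\end{lemma}

\begin{proof}
All constants below are independent of $R$. Fix $0<\theta<\min(\beta\alpha,\pi-\alpha)$ and let $K$ be the closed cone $|\arg s|\le\theta$.

We first check that $U_R+K\subset U_R$. At a point $t$ of the upper side of $\partial U_R$ we have $0\le\arg t<\alpha$. Moving $t$ in a direction $e^{i\theta'}\in K$ moves $\zeta$ in a direction of argument
$$\theta'-(1-\beta)\arg t\in(\beta\alpha-\pi,\beta\alpha),$$
that is, strictly towards the side of the boundary line on which $\Sigma$ lies. The lower side is symmetric. Hence a ray with direction in $K$ cannot leave $U_R$.

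Put $\varepsilon=\pi\sin\theta$. For large $R$, each of the weights $\omega=|t|$, $\log|t|$, $e^{-\real\Phi}$ satisfies $\omega(t+s)\le e^{\varepsilon|s|}\omega(t)$ for $t\in U_R$ and $s\in K$. Let $\Lambda=\frac12+\partial K$, oriented upwards. For $W$ holomorphic on $U_R$ with $W,W'=O(\omega)$, we use a variant of N\"orlund's summation formula \cite{Nor}:
$$\mathcal SW(t)=-W'(t)+\frac1{2\pi i}\int_\Lambda W(t+s)\frac{\pi^2\,ds}{\sin^2\pi s}.$$
The kernel is $O(e^{-2\varepsilon|s|})$ on $\Lambda$, so $\mathcal SW$ is holomorphic and $O(\omega)$. Replacing $t$ by $t+1$ amounts to replacing $\Lambda$ by $\Lambda+1$. The only pole between these paths is $s=1$, with residue $W'(t+1)$. Thus
$$\mathcal SW(t+1)-\mathcal SW(t)=W'(t).$$

For part 1, let $W$ be the primitive of $g$ obtained by integrating along the segments of $\Sigma$ that start at the vertex. Along such a path $|dt|\le d|t|/\cos(\beta\alpha)$. Therefore $W=O(|t|)$, or $W=O(\log|t|)$ under the second hypothesis. We set $T_0g=\mathcal SW-\mathcal SW(R+1)$.

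For part 2, it suffices to find a primitive $W=O(e^{-\real\Phi})$ of
$$e^{-\Phi(t+1)}g(t)=O\bigl(|t|^{\gamma-1}e^{-\real\Phi(t)}\bigr)$$
and to set $Tg=e^\Phi\mathcal SW$.

If $\gamma=0$, then $e^{-\real\Phi}$ is comparable to $|t|^{-\real c}$. We integrate from infinity along $[1,\infty)t\subset U_R$ when $\real c>0$, and from the vertex as above when $\real c<0$.

If $\gamma>0$, the integrand is $O(|e^{-c\zeta/\gamma}|\,|d\zeta|)$. When $\real(ce^{i\theta'})>0$ for some $|\theta'|\le\beta\alpha$, we integrate from infinity along $\zeta+\R_+e^{i\theta'}\subset\Sigma$. Otherwise, by the choice of $\alpha$, $\real(ce^{i\theta'})<0$ for all $|\theta'|\le\beta\alpha$, and we integrate along the segment from the vertex. In both cases $\real\Phi$ grows at a rate bounded from below as we move away from $\zeta$ along the path. This gives the bound on $W$.

Continuity follows by dominated convergence.
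\end{proof}

In the next two proofs, a subscript $1$ denotes the value of a coordinate after applying $F$, and powers and logarithms are principal.

\begin{proof}[Proof of Proposition~\ref{separatrix}]
Put $q=q(S)$. After blowing up along $S$, we may assume that $S=\{y=\hat y(x)\}$. Given $M\ge q+2$, a polynomial change of the coordinate $y$ makes $\hat y=O(x^M)$. After rescaling $x$,
$$x_1=x-\tfrac1qx^{q+1}+O(x^{q+2},y),\qquad y_1=\bigl(1+c_0x^j+O(x^{j+1},y)\bigr)y+O(x^M),$$
where $1\le j\le q$, and $c_0\ne0$ if $j<q$. Increasing $M$ modifies the coefficient of $y$ by $O(x^{q+1})$, so $j$ and $c_0$ do not depend on $M$.

Fix an integer $L>\max(2,|c_0|)$, and then $M\ge q(L+2)$. Given $\xi$ with $\xi^q=1$, introduce the coordinates $(w,\eta)$ by
$$x=\xi w^{-1/q},\qquad y=w^{-L}\eta.$$
Put $\gamma=1-j/q$. Put $c=c_0\xi^j$ if $j<q$, and $c=c_0+L$ if $j=q$; in the latter case $\real c>0$. As $w\to\infty$ with $|\arg w|<5\pi/6$ and $|\eta|\le2$, we have uniformly
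\begin{equation}\label{eq:weta}
w_1=w+1+o(1),\qquad \eta_1=\eta+(c+o(1))w^{\gamma-1}\eta+O(|w|^{L-M/q}).
\end{equation}

For $0<\delta<1/2$, let $\mathcal K$ be the set of pairs $(w(t),\eta(t))$ of holomorphic functions on $U_R$ with $|w-t|\le\delta|t|$ and $|\eta|\le1$. It is convex, and compact by Montel's theorem. Define on $\mathcal K$ the continuous map
$$\Theta(w,\eta)=\bigl(t+T_0(w_1-w-1),\ T(\eta_1-\lambda\eta)\bigr).$$
By \eqref{eq:weta}, as $R\to\infty$,
$$w_1-w-1=o(1),\qquad |\eta_1-\lambda\eta|\le(C_1\delta+o(1))|t|^{\gamma-1},$$
with $C_1$ independent of $\delta$ and $R$. If we take $\delta$ small and then $R$ large, Lemma~\ref{linear} shows that $\Theta(\mathcal K)\subset\mathcal K$. The Schauder--Tychonoff theorem gives a fixed point, which satisfies $w(t+1)=w_1$ and $\eta(t+1)=\eta_1$. It therefore defines a petal. Along each of its orbits $w(t+n)\sim n$, so $n^{1/q}x(t+n)\to\xi$. The $q$ choices of $\xi$ thus give distinct petals.

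It remains to see that the orbits are asymptotic to $S$. Take $M'>M$, let $\hat y_{M'}$ be the truncation of $\hat y$ modulo $x^{M'}$, and put $\bar\eta=w^L(y-\hat y_{M'}(x))$. On the petal we have $|\bar\eta|\le2$ for large $t$. By \eqref{eq:weta} with $M'$ in place of $M$,
$$\bar\eta(t+1)-\bar\eta(t)=(c+o(1))w(t)^{\gamma-1}\bar\eta(t)+O(|t|^{-\kappa-1}),\qquad\kappa=M'/q-L-1>0.$$
We claim that $\bar\eta(t+n)=O(n^{-\kappa})$ for each $t$.

Suppose that $\gamma>0$ and that $\bar\eta=O(|t|^{-\nu})$ on a sector around $\R_+$, with $0\le\nu\le\kappa$. By Cauchy's estimates, the left-hand side is $O(|t|^{-\nu-1})$ on any narrower sector, and the equation gives $\bar\eta=O(|t|^{-\nu-\gamma})$ there. Finitely many such steps prove the claim.

Suppose that $\gamma=0$. The multipliers $1+(c+o(1))/n$ along an orbit eventually have modulus at least $1$, and their product tends to infinity. Since $\bar\eta$ is bounded, solving the recurrence from infinity gives $|\bar\eta(t+n)|\le\sum_{i\ge n}O(i^{-\kappa-1})$, which proves the claim.

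Hence $y-\hat y_{M'}(x)=O(|x|^{M'-q})$ along every orbit, and $M'$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{saddlenode}]
Write $X=\log F$, $z=x^ay^b$ and
$$V=x\bigl(\rho+O(x,y)\bigr)\partial_x+\bigl(\kappa y^{r+1}+O(x,y^{r+2})\bigr)\partial_y,\qquad \rho\kappa\ne0,\quad r\ge1.$$
Let $\mathfrak m$ be the maximal ideal. The derivation $V$ preserves the ideals $(x)$ and $x\mathfrak m$, so $X^j(x)\in zx\mathfrak m$ and $X^j(y)\in(zx)$ for $j\ge2$. Therefore
$$x_1=x\bigl(1+z(\rho+O(x,y))\bigr),\qquad y_1=y+z\bigl(\kappa y^{r+1}+O(x,y^{r+2})\bigr).$$
Choose constants $x_0,y_0$ with $y_0^r=a\rho/(r\kappa)$ and $x_0^ay_0^b=-1/(a\rho)$, and introduce the coordinates $(w,v)$ by
$$x=x_0w^{-1/a}v^{b/(ar)},\qquad y=y_0v^{-1/r}.$$
Then $z=-1/(a\rho w)$.

Take $U_R$ and $T_0$ from Lemma~\ref{linear}, say with $\gamma=0$ and $c=1$. For $0<\delta<1/2$, let $\mathcal K$ be the compact convex set of pairs of holomorphic functions on $U_R$ with
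$$|w-t|\le\delta|t|,\qquad |v-\log t|\le\tfrac12\log|t|.$$
For such a pair and large $R$, $|y|$ is comparable to $(\log|t|)^{-1/r}$ and $|x|\le|t|^{-1/(2a)}$. In particular $|x|\le|y|^{r+2}$. From $w_1=w(x_1/x)^{-a}(y_1/y)^{-b}$ and $v_1=v(y_1/y)^{-r}$ we get
$$w_1=w+1+O(y),\qquad v_1=v+\frac{1+O(y)}{w}.$$

For $\tau=(\tau_1,\tau_2)$ in the unit bidisc, define
$$\Theta_\tau(w,v)=\Bigl(t+\tau_1+T_0(w_1-w-1),\ \log t+\tau_2+T_0\bigl(v_1-v-\log(1+1/t)\bigr)\Bigr).$$
As $R\to\infty$, the first argument of $T_0$ is $o(1)$, and the second is bounded by $(2\delta+o(1))/|t|$. So for $\delta$ small and $R$ large, every $\Theta_\tau$ maps $\mathcal K$ into itself and has a fixed point. This fixed point defines a petal, on which $x=O(|y|^n)$ for every $n$. Its orbits are therefore asymptotic to $\{x=0\}$.

At $t=R+1$ the fixed point takes the value $(R+1+\tau_1,\log(R+1)+\tau_2)$. Hence there is an open subset of $\C^2$ all of whose orbits eventually lie in these petals. The preimages of countably many petals under the iterates of $F$ have measure zero, so uncountably many of the petals are distinct.
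\end{proof}

\begin{example}
The only characteristic direction of
$$F(x,y)=(x+y^2-x^2y,\ y+xy^2)$$
is $[1:0]$. It is tangent to the line of fixed points $y=0$, so \cite[Theorem~1]{LR} yields no parabolic curve. Lemma~\ref{smoothfixed}, with the variables exchanged, gives
$$N(F,[1:0])=N(F)=(xy,\,y-x^2)_0=3.$$
Thus at least three petals are tangent to $[1:0]$.
\end{example}

\section{Isolated fixed points and sharpness}

\begin{proof}[Proof of Theorem~\ref{main2}]
Since $F^{-1}$ has the same multiplicity as $F$, it is enough to consider $F$. If $DF(0)=I$, then $N(F)=\mu-1$ and Theorem~\ref{total} applies.

Otherwise, we may write $F=(x+f,y+g)$ with $f=y+O(\|(x,y)\|^2)$ and $\ord g\ge2$. Then $\mu$ is the order of $g$ along the smooth curve $f=0$. In particular, the coefficient $c$ of $x^2$ in $g$ is nonzero exactly when $\mu=2$. Blow up the origin and let $p=[1:0]$. We have
$$F_p(x,u)=\Bigl(x+xP,\ u+\frac{Q}{1+P}\Bigr),\qquad P=\frac{f(x,xu)}x,\quad Q=\frac{g(x,xu)}x-uP.$$
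Here $Q(0,u)=-u^2$ and $(P,Q)_0=\mu-1$. So $F_p$ has an isolated fixed point of multiplicity $\mu+1$, and its linear part is $(x,u)\mapsto(x,u+cx)$.

On the exceptional line, $F_p$ acts as $u\mapsto u/(1+u)$. By Lemma~\ref{petals}, the only petal that meets this line is $t\mapsto(0,1/t)$. All other petals of $F_p$ project to distinct petals of $F$.

If $\mu\ge3$, then $F_p$ is tangent to the identity and has at least $\mu$ petals, so $F$ has at least $\mu-1$. If $\mu=2$, the case just proved applies to $F_p$ and gives two petals, so $F$ has at least one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
The function $G$ is a first integral of $hH_G$. Hence the free separatrices are the branches of $G=0$ on which $h$ does not vanish identically, and every non-trivial orbit converging to $0$ lies in one of them.

Apply the Leau--Fatou theorem on the normalization of such a branch $S$. It gives $q(S)$ petals, which eventually contain all the non-trivial orbits of $S$ converging to $0$. By Lemma~\ref{petals}, $F$ has no other petals.

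So the number of petals is finite, and the second alternative of Theorem~\ref{total} holds for $F$ and for its transform at each characteristic direction. There are therefore exactly $N(F)$ petals, and exactly $N(F,[v])$ of them are tangent to $[v]$. If $h=1$, the fixed point is isolated and $N(F)=\mu-1$.
\end{proof}

For instance, $h=1$ and $G=xy^2+x^{\mu-1}$ give a germ with exactly $\mu-1$ petals for each $\mu\ge4$, that is, for every multiplicity that a tangent to the identity germ can have.

\begin{example}
The maps with a wandering Fatou component constructed in \cite{Ast} have the form
$$F(x,y)=\Bigl(x+\frac{\pi^2}4y+x^2+O(x^3),\ y-y^2+O(y^3)\Bigr).$$
It is shown in \cite{LR} that they have a parabolic curve outside the invariant line $y=0$. Here $\mu=4$, and exactly one petal meets that line. By Theorem~\ref{main2}, at least two petals lie outside it.
\end{example}

\section{Higher dimension}

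Give the coordinates $z_1,\dots,z_n$ positive weights $d_1,\dots,d_n$. We call $F\in\Diff\Cd n$ \emph{semi-quasihomogeneous} if there is a polynomial map $Z$ with $Z^{-1}(0)=\{0\}$ such that each $Z_i$ is quasihomogeneous of degree $d_i+1$, and all the monomials of $F_i-z_i-Z_i$ have larger degree.

\begin{theorem}\label{higher}
A semi-quasihomogeneous germ $F\in\Diff\Cd n$ of multiplicity $\mu$ has at least $\mu-1$ petals.
\end{theorem}

With $d_i=1/k$, this covers every tangent to the identity germ of order $k+1$ that has no degenerate characteristic direction, and gives $(k+1)^n-1$ petals. The theorem of \'Ecalle and Hakim reaches this number only when all the characteristic directions are simple. Multiple directions are handled with the following lemma.

\begin{lemma}\label{halfplane}
Let $b$ be a holomorphic vector field with an isolated zero at $0\in\C^m$ and $\det Db(0)=0$. Then $b$ has a non-constant solution $u_0(\tau)$, defined for $\real\tau>0$, that tends uniformly to $0$ as $\real\tau\to+\infty$.
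\end{lemma}

\begin{proof}
Let $\mathbb B$ be a small closed ball centered at $0$ that contains no other zero of $b$. For small $\delta>0$ outside a countable set, the field $b_\delta(u)=b(u)-\delta u$ has the eigenvalue $-\delta$ and no eigenvalue $-j\delta$ with $j\geq 2$ an integer. By the Briot--Bouquet theorem, it then has a solution $\psi(e^{-\delta\tau})$, where $\psi$ is a non-constant holomorphic germ with $\psi(0)=0$.

By Liouville's theorem, there is a largest disc centered at $0$ to which $\psi$ extends with values in $\mathbb B$. The flow of $b_\delta$ is defined on $\mathbb B$ for a time independent of $\delta$. So $\psi$ extends past this disc, and by maximality it meets $\partial\mathbb B$ at a point of the boundary circle.

After a translation of $\tau$, we get solutions $u_\delta$ with $u_\delta(0)\in\partial\mathbb B$ and $u_\delta(\tau)\in\mathbb B$ for $\real\tau\ge0$. They are defined and uniformly bounded on a fixed larger half-plane. Let $u_0$ be a limit as $\delta\to0$. It is a solution of $b$, and it is non-constant because $u_0(0)\in\partial\mathbb B$. Any limit of translates $u_0(\tau+\tau_j)$ with $\real\tau_j\to+\infty$ is an entire solution with values in $\mathbb B$. It is therefore constant and equal to $0$.
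\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
Let $\mathcal D=\operatorname{diag}(d_i)$ and $Y(z)=Z(z)+\mathcal Dz$. Rouch\'e's theorem on small weighted spheres shows that $Z$ has multiplicity $\mu$. On large weighted spheres, it shows that $Y$ has $\mu$ zeros in $\C^n$, counted with multiplicity. The origin is a simple zero of $Y$.

If we put $\phi(t)=t^{-\mathcal D}\chi(t)$ with $\chi$ bounded, the equation of petals becomes
$$\chi(t+1)-\chi(t)=t^{-1}Y(\chi(t))+O(|t|^{-1-\varepsilon_0})$$
for some $0<\varepsilon_0\le1$.

Let $\chi_\infty\ne0$ be a zero of $Y$. Let $\chi_0(\tau)$ be a solution of $Y$, possibly constant, that tends uniformly to $\chi_\infty$ on a half-strip $\{\real\tau>\tau_0,\ |\imag\tau|<\pi\}$. Let $\lambda_i$ be the eigenvalues of $J=DY(\chi_\infty)$. Choose $0<\varepsilon<\varepsilon_0$ such that $\varepsilon<|\real\lambda_i|$ whenever $\real\lambda_i<0$. For $\chi(t)=\chi_0(\log t)+t^{-\varepsilon}\eta(t)$ with $\eta$ bounded, the equation reads
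$$\eta(t+1)-\eta(t)=t^{-1}(J+\varepsilon I)\eta(t)+o(|t|^{-1}).$$
Take a basis in which $J$ is triangular with very small off-diagonal entries. Apply part 2 of Lemma~\ref{linear} to the $i$-th component, with $\gamma=0$ and $c_i=\lambda_i+\varepsilon$; the domain $U_R$ is the same for all $i$. As in the proof of Proposition~\ref{separatrix}, the Schauder--Tychonoff theorem gives a solution with all $|\eta_i|\le1$. We obtain a petal with
\begin{equation}\label{eq:chi}
t^{\mathcal D}\phi(t)=\chi_0(\log t)+O(|t|^{-\varepsilon}).
\end{equation}
Different zeros $\chi_\infty$ give different petals. This proves the theorem when all the zeros of $Y$ are simple.

Assume now that $\chi_\infty$ is a multiple zero; we show that there are uncountably many petals. Since $Z(\chi_\infty)\ne0$, there are coordinates $(\sigma,u)$ centered at $\chi_\infty$ in which $Z=\partial_\sigma$. The relation $[Y,Z]=Z$ gives
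$$Y=(-\sigma+a(u))\partial_\sigma+b(u)\partial_u,$$
where $a(0)=0$ and $b$ satisfies the hypotheses of Lemma~\ref{halfplane}.

Suppose first that $Db(0)$ has an eigenvalue with negative real part. Then $\real c_i<0$ for at least two indices $i$. Take $\chi_0\equiv\chi_\infty$. For two such indices, we add to the operator $T$ a multiple of $(t/(R+1))^{c_i}$, which solves the homogeneous equation and is bounded independently of $R$. In this way we can prescribe arbitrary small values for the two components $\eta_i(R+1)$ of the fixed point. A linear projection to $\C^2$ of the resulting points $\phi(R+1)$ then contains an open set. This is impossible with countably many petals.

Suppose finally that $Db(0)$ has no such eigenvalue, and take $u_0$ from Lemma~\ref{halfplane}. For large $\tau_0$, the functions $u_0$ and
$$\sigma_0(\tau)=\int_{\tau_0}^\tau e^{s-\tau}a(u_0(s))\,ds$$
define a solution $\chi_0$ of the kind considered above. Its real translates $\chi_0(\tau+s)$ give petals $\phi_s$.

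If $\phi_s$ and $\phi_{s'}$ were the same petal for some $s\ne s'$, then \eqref{eq:chi} would give $\chi_0(\tau+s)-\chi_0(\tau+s')=O(e^{-\varepsilon\tau})$ for real $\tau$. Summing along progressions of step $|s-s'|$, we would get $u_0(\tau)=O(e^{-\varepsilon\tau})$. But in a suitable Hermitian norm we have $\real\langle b(u),u\rangle\ge-\frac\varepsilon2\|u\|^2$ near $0$. Hence $\|u_0(\tau)\|$ is bounded from below by a positive multiple of $e^{-\varepsilon\tau/2}$, a contradiction. So the petals $\phi_s$ are all distinct.
\end{proof}

\end{document}
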